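\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\sdp}{\operatorname{sdp}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cut}[1]{\lVert #1\rVert_{\square}}
\newcommand{\one}[1]{\lVert #1\rVert_{1}}
\newcommand{\rt}{\tilde r}

\title{Matching Offline Approximations for Clustering, Ranking and Graph Editing in Dynamic Streams}
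\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Correlation clustering, ranking from pairwise comparisons and graph editing all ask for a structure that contradicts as few pairwise observations as possible. In this paper, we study how much approximation quality is lost when the observations arrive in a dynamic stream and the algorithm has one pass, near-linear memory and polynomial time.

Our main contribution is a black-box reduction that loses only a factor $1+\eps$ against any offline algorithm. It applies whenever the feasible solutions, viewed as Boolean matrices, have polylogarithmic factorization norm. This includes partitions, linear orders, binary matrices of bounded rank and interval graphs. If the offline algorithm works in near-linear memory, then so does ours, post-processing included. Thus, for these problems, any number of passes can be replaced by one.

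As a consequence, we obtain single-pass polynomial-time approximation schemes for feedback arc set in tournaments and for Kemeny rank aggregation. The earlier semi-streaming schemes need exponential time [Chakrabarti, Ghosh, McGregor, Vorotnikova SODA'20] or an unbounded number of passes [Baweja, Jia, Woodruff ITCS'22]. A reduction of this kind was known for correlation clustering [Assadi, Khanna, Putterman STOC'25]. We also prove a dichotomy for edge editing to hereditary graph properties. Either every finite approximation requires $\Omega(n^2)$ bits, or one pass and $n^{2-\Omega(1)}$ bits match every constant offline ratio up to a factor $1+\eps$.
\end{abstract}

\section{Introduction}

We consider problems in which the input gives an opinion on each pair of $n$ elements, and the goal is to find a consistent structure with the fewest \emph{disagreements}. In \emph{correlation clustering}~\cite{BBC}, the opinions are ``similar'' or ``dissimilar'', and the structure is a partition. In \emph{feedback arc set in tournaments}, each opinion names the winner of a pair, and the structure is a linear order. Allowing many opinions per pair gives \emph{consensus clustering} and \emph{Kemeny rank aggregation}. Ailon, Charikar and Newman~\cite{ACN} treated these four problems together by pivoting. Editing a graph into a prescribed class has the same form.

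The input has quadratic size, whereas a partition or an order takes only $\Ot(n)$ bits.\footnote{The $\Ot$-notation suppresses factors polylogarithmic in $n$. An event holds with high probability (w.h.p.) if it fails with probability $O(n^{-c})$, for a constant $c$ of our choice.} It is therefore natural to solve these problems with $\Ot(n)$ memory and a single pass. Cambus, Kuhn, Lindy, Pai and Uitto~\cite{CKLPU} showed that the ratio $3$ of the pivot algorithm for correlation clustering survives these restrictions up to $\eps$, even when edges can be deleted. We show that the same is true of \emph{every} algorithm, for a large class of such problems.

The class is defined by one parameter. A family of Boolean matrices has \emph{width} $\gamma$ if each member can be written as $X_{ij}=\langle u_i,v_j\rangle$ with vectors of length at most $\sqrt\gamma$. This is the factorization norm, usually denoted by $\gamma_2$. Partitions have width $1$ and linear orders have width $O(\log n)$.

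\begin{theorem*}[Main Theorem, informal version]
Suppose that the feasible solutions have polylogarithmic width, and that disagreements can be minimized within a constant factor $\alpha$ in polynomial time. Then a polynomial-time algorithm obtains a $(1+\eps)\alpha$-approximation, w.h.p., from one pass over a dynamic stream with $\Ot(n)$ bits. If the offline algorithm needs only $\Ot(n)$ bits of working memory, then the memory bound also covers the post-processing.
\end{theorem*}

\paragraph{State-of-the-Art in Semi-Streaming.}
With unlimited time, these problems are easy: a small sketch estimates the cost of every solution, and one can try them all. This gives $(1+\eps)$-approximations for correlation clustering~\cite{ACGMW}, and for tournaments and rank aggregation~\cite{CGMV}. The difficulty is to use a sketch in polynomial time.

For tournaments, sorting by the number of wins is a $5$-approximation~\cite{CFR}. To our knowledge, this was the best ratio available with one pass, $\Ot(n)$ space and polynomial time. With $p$ passes and $\Ot(n^{1+1/p})$ space, one can obtain ratio $3$~\cite{CGMV} and even $1+\eps$~\cite{BJW}. This trade-off reaches $\Ot(n)$ space only at $p=\Omega(\log n/\log\log n)$. We obtain ratio $1+\eps$ in one pass (Corollary~\ref{cor:ranking}). See~\cite{GK} for further results on streaming tournaments.

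For correlation clustering, single-pass algorithms with ratios $5$~\cite{BCMT} and $3+\eps$~\cite{CKLPU,CM} were followed by the reduction of Assadi, Khanna and Putterman~\cite{AKP}, which matches any offline ratio. Their work is the closest to ours. They recover a spectral sparsifier, turn it into a fractional graph by convex programming, and round that to a simple graph. We follow their plan of building a substitute input for the offline algorithm. Their argument relies on expressing the cost of a partition through undirected cuts, which is not possible for a ranking. Moreover, they bound the memory only while the stream is being read.

\begin{remark}
We do not improve any offline ratio. In particular, for unweighted correlation clustering, the ratio we obtain already follows from~\cite{AKP,GS}. The new results are the general reduction, its small-space implementation, and their consequences for other problems.
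\end{remark}

\subsection{Related Works on Clustering and Ranking}

Feedback arc set in tournaments has a polynomial-time approximation scheme, also when the two directions of each pair carry nonnegative weights that sum to one~\cite{KS}. For correlation clustering, rounding the standard LP gives ratio $2.06$ on complete graphs and $3$ on complete multipartite graphs~\cite{CMSY}. The cluster LP~\cite{Cao24,Cao25} led to ratio $1.485+\eps$ and then $1.3865+\eps$~\cite{GS} on complete graphs. Approximating a binary matrix by one of fixed rank, over $\mathbb F_2$ or the Boolean semiring, also has an approximation scheme~\cite{Ban,Fomin}. We use these algorithms only as black boxes.

\subsection{A High Level Technical Overview}

Suppose that we hold a solution of cost $r$. Subtracting it from the input leaves a \emph{residual} matrix of total absolute value $r$. A sample of $\Ot(n)$ residual entries approximates the residual in cut norm up to a small fraction of $r$. By Grothendieck's inequality, this controls the cost of all solutions of small width at once. The connection between the cut norm and this inequality is used in~\cite{AN}, and the corresponding sampling bound appears in~\cite{SS}.

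The sample is not a legal input for the offline algorithm, because its few entries have large weights. We therefore compute a legal input that agrees with it in cut norm. Running the offline algorithm on this input gives a solution whose true cost is at most $\alpha\cdot\opt+\eps r/4$. The additive error shrinks along with $r$, so $O(\log n)$ rounds give a multiplicative guarantee. A similar iteration is used for active learning in~\cite{ABE}. All our rounds take place after the stream: as in graph sketching~\cite{AGM}, each round subtracts the current solution from its own fresh sketch.

It remains to handle the substitute input, which may be dense, in near-linear memory. We represent it by a short list of sign vectors. The list is built by boosting, as in proofs of the weak regularity lemma and the dense model theorem~\cite{FK,RTTV,TTV}. An entropy potential keeps the list short regardless of the density of the residual. We find the sign vectors in small space by following approximate eigenvectors through the cube and freezing the coordinates that reach its boundary. This combines ideas from~\cite{BF,Tre}.

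\subsection{The Problems and the Streaming Model}\label{sec:model}

We index the entries of an $n\times n$ matrix by $e=(i,j)$ and write $\circ$ for the entrywise product.

\begin{definition}
A \emph{fitting problem} consists, for each $n$, of a nonzero matrix $W$ of nonnegative integers bounded by $\poly(n)$ and a nonempty family $\cX\subseteq\{0,1\}^{n\times n}$. An \emph{instance} is an integer matrix $A$ with $0\le A\le W$. The goal is to find $X\in\cX$ minimizing
\[
 \cost_A(X)=\sum_e |A_e-W_eX_e| .
\]
We denote the minimum by $\opt$. The problem has \emph{width} $\gamma\ge1$ if for every $X\in\cX$ there are real vectors $u_i,v_j$ of length at most $\sqrt\gamma$ with $X_{ij}=\langle u_i,v_j\rangle$ whenever $W_{ij}>0$.
\end{definition}

Thus, $W_e$ is the number of opinions on the pair $e$, and $A_e$ of them are positive. For graphs and tournaments, $W_{ij}=1$ if $i<j$, and $W_{ij}=0$ otherwise. We assume that at the end of the stream each entry of $W$ can be computed in polynomial time with $\Ot(n)$ bits.

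A \emph{dynamic stream} is a sequence of polynomially many updates $(e,z)$, each adding a polynomially bounded integer $z$ to $A_e$. The matrix starts at zero and must be an instance at the end. The stream does not depend on the random choices of the algorithm.

An offline algorithm \emph{runs in $S$ bits} if it uses $S$ bits of working memory when given read-only access to the entries of the instance. Its output must be an $S$-bit description from which each $X_e$ can be computed in polynomial time with $S$ bits. This covers streaming algorithms with any number of passes, since a pass can be simulated by enumerating the entries. We assume that offline guarantees hold w.h.p. If a guarantee holds in expectation or with constant probability, we take the best of $O(\eps^{-1}\log n)$ runs and lose at most a factor $1+\eps$.

\subsection*{Organization of the Paper}
Section~\ref{sec:alg} presents the algorithm and its streaming implementation. Section~\ref{sec:analysis} proves the main theorem. Section~\ref{sec:apps} derives the applications and the lower bounds.

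\section{The Residual-Refinement Algorithm}\label{sec:alg}

For a real $n\times n$ matrix $Z$, let
\[
 \one Z=\sum_e|Z_e|,\qquad
 \cut Z=\max_{x,y\in\{-1,1\}^n}x^{\top}Zy,\qquad
 \sdp(Z)=\max_{\|u_i\|,\|v_j\|\le1}\sum_{i,j}Z_{ij}\langle u_i,v_j\rangle .
\]
All three are norms, and $\cut Z\le\one Z$. We call $\cut Z$ the cut norm. Grothendieck's inequality (see~\cite{AN}) gives
\begin{equation}\label{eq:groth}
 \cut Z\le\sdp(Z)\le2\cut Z .
\end{equation}

Fix a fitting problem of width $\gamma$, an $\alpha$-approximation algorithm $\cA$ for it, and $\eps\in(0,1)$. Set
\[
 \delta=\frac1{\lceil1200\alpha\gamma/\eps\rceil},\qquad
 M=\one W,\qquad
 T=\lceil\log_2M\rceil+1,\qquad
 K=\frac{1000n}{\delta^2}.
\]
We assume $1/\delta\le n$, since otherwise the memory bounds below allow us to store the whole input. The algorithm has two versions, which use the sampling accuracy
\[
 \eta=\delta\ \text{ in version (a)},\qquad \eta=\delta^2/10\ \text{ in version (b)}.
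\]
Let $s$ be the least power of two that is at least $8n/\eta^2$. Let $Q$ be the least power of two that is at least $\max(s,2n^2)$.

\begin{definition}\label{def:model}
Let $\sigma$ be a matrix of signs, and let $\widetilde D\ge0$ be a matrix with $\one{\widetilde D}=\rt$. A \emph{model} of $(\sigma,\widetilde D)$ is a matrix $\overline D$ whose entries are multiples of $1/Q$ and that satisfies
\[
 0\le\overline D\le W,\qquad
 \one{\overline D}\le2\rt,\qquad
 \cut{\sigma\circ(\overline D-\widetilde D)}\le26\delta\rt .
\]
\end{definition}

The two versions compute a model in different ways, described in Sections~\ref{sec:sample} and~\ref{sec:small}. The remaining steps are common to both and are given in Algorithm~\ref{alg:main}.

\begin{algorithm}[ht]
\caption{Residual-Refinement}\label{alg:main}
\DontPrintSemicolon
\KwIn{An instance $A$ and an offline algorithm $\cA$}
$X\gets$ the zero matrix\;
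\For{round $t=1,\dots,T$}{
 Let $R=A-W\circ X$ and $r=\one R$, and let $\sigma_e=1-2X_e$ for all $e$.\;
 Obtain an integer $\rt$ with $|\rt-r|\le\eta r$.\label{line:norm}\;
 \eIf{$\rt\le K$}{
  Recover $R$ exactly and set $B=W\circ X+R$.\label{line:exact}\;
 }{
  Draw $s$ independent entries, each equal to $e$ with probability $|R_e|/r$.\label{line:sample}\;
  Let $\widetilde D_e$ be $\rt/s$ times the number of times $e$ was drawn.\;
  Compute a model $\overline D$ of $(\sigma,\widetilde D)$.\;
  Pick a $4n$-wise independent uniform hash function $h\colon[n]^2\to\{0,\dots,Q-1\}$.\;
  Set $\widehat D_e=\lfloor\overline D_e+h(e)/Q\rfloor$ for all $e$, and $B=W\circ X+\sigma\circ\widehat D$.\label{line:round}\;
 }
 $X\gets\cA(B)$\;
}
\Return{$X$}\;
\end{algorithm}

\begin{theorem}[Main Theorem, formal version]\label{thm:main}
Let $\cA$ be a polynomial-time $\alpha$-approximation algorithm for a fitting problem of width $\gamma$, and let $\eps\in(0,1)$. W.h.p., Algorithm~\ref{alg:main} returns $X\in\cX$ with $\cost_A(X)\le(1+\eps)\alpha\cdot\opt$. It runs in polynomial time with one pass over a dynamic stream, within either of the following memory bounds.
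\begin{enumerate}
\item[(a)] It uses $\Ot(n(\alpha\gamma/\eps)^2)$ bits during the stream and polynomial space afterwards.
\item[(b)] If $\cA$ runs in $S$ bits, it uses $O(S)+\Ot(n(\alpha\gamma/\eps)^4)$ bits in total, including the post-processing.
\end{enumerate}
\end{theorem}

The dependence on $n$ and $\gamma$ in (a) is optimal up to logarithmic factors (Remark~\ref{rem:lower}).

\subsection{Implementation in Dynamic Streams}

Only Lines~\ref{line:norm}, \ref{line:exact} and~\ref{line:sample} access the input. We implement them with three known tools.

\begin{lemma}\label{lem:tools}
Let an integer vector $R$ of dimension $n^2$ be given by a dynamic stream, with entries of either sign. There are polynomial-time single-pass algorithms for the following tasks.
\begin{enumerate}
\item[(i)] Estimate $\one R$ within a factor $1\pm\eta$ w.h.p., using $\Ot(\eta^{-2})$ bits~\cite{Ind}.
\item[(ii)] If $R$ has at most $k$ nonzero entries, report any requested entry exactly, with all answers correct w.h.p., using $\Ot(k)$ bits~\cite{CCF}.
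\item[(iii)] If $R\ne0$, output an index whose distribution is within total variation distance $n^{-c}$ of $(|R_e|/\one R)_e$, for any fixed $c$, using $\Ot(1)$ bits~\cite{JW}.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:stream}
W.h.p., all accesses of Algorithm~\ref{alg:main} to its input can be simulated after one pass with $\Ot(n/\eta^2)$ bits.
\end{lemma}
\begin{proof}
For each round, keep one copy of (i) with accuracy $\eta/2$, one copy of (ii) with $k=2K$, and $s$ copies of (iii). All copies use independent randomness and receive the whole stream. Together, they take $\Ot(T(\eta^{-2}+K+s))=\Ot(n/\eta^2)$ bits.

At the start of round $t$, feed the updates $(e,-W_eX_e)$ to the copies for that round. They now summarize $R$. The matrix $X$ depends only on the input and on the randomness of earlier rounds. Hence Lemma~\ref{lem:tools} applies after conditioning on those rounds.

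Since $r$ is an integer, rounding its estimate to the nearest integer at most doubles the error. This gives $\rt$. If $\rt\le K$, then $r\le2K$, so $R$ has at most $2K$ nonzero entries and (ii) applies. Otherwise $R\neq 0$, and the outputs of (iii) can be coupled with exact samples, except with probability $sn^{-c}$. A union bound over the rounds finishes the proof.
\end{proof}

\section{Approximation Analysis of Residual-Refinement}\label{sec:analysis}

The core of the analysis is the following guarantee for one round.

\begin{lemma}\label{lem:round}
In each round, w.h.p., $B$ is an instance and $\cut{B-A}\le30\delta r$. The matrix $B$ is computed in polynomial time. In version (b), it can be constructed, stored and queried with $\Ot(n/\delta^4)$ bits, given access to the entries of $X$.
\end{lemma}

If $\rt\le K$, then $B=A$, and its entries are supplied by Lemma~\ref{lem:tools}(ii). Throughout Sections~\ref{sec:sample} to~\ref{sec:rounding}, we therefore fix a round with $\rt>K$. In such a round,
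\begin{equation}\label{eq:large}
 0.99r\le\rt\le1.01r\qquad\text{and}\qquad r\ge500n/\delta^2 .
\end{equation}
Let $D^*_e=|R_e|$. Since $0\le A\le W$ and $X$ is Boolean, we have
\[
 0\le D^*\le W,\qquad R=\sigma\circ D^*,\qquad \one{D^*}=r .
\]

\subsection{Analyzing the Sample}\label{sec:sample}

\begin{lemma}\label{lem:sample}
With probability at least $1-2e^{-2n}$, we have $\cut{\sigma\circ(\widetilde D-D^*)}\le2\eta r$.
\end{lemma}
\begin{proof}
Fix $x,y\in\{-1,1\}^n$. Each sampled entry $(i,j)$ gives a value $\sigma_{ij}x_iy_j\in\{-1,1\}$ with expectation $x^\top Ry/r$. Let $\mu$ be the average of these $s$ values. By Hoeffding's inequality, $|\mu-x^\top Ry/r|\le\eta$ except with probability $2e^{-s\eta^2/2}\le2e^{-4n}$. When this holds,
\[
 |x^\top(\sigma\circ\widetilde D)y-x^\top Ry|
 =|\rt\mu-x^\top Ry|\le|\rt-r|+\eta r\le2\eta r .
\]
Take a union bound over the $4^n$ pairs $(x,y)$.
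\end{proof}

From now on, we condition on this event. If polynomial space is available, finding a model is a convex problem.

\begin{lemma}\label{lem:convex}
In version (a), a model can be found in polynomial time.
\end{lemma}
\begin{proof}
Minimize $\sdp(\sigma\circ(D-\widetilde D))$ over the polytope $0\le D\le W$, $\sum_eD_e\le2\rt$. The objective is convex and can be evaluated by semidefinite programming. The point $D^*$ is feasible, and its value is at most $4\delta r$ by Lemma~\ref{lem:sample} and~\eqref{eq:groth}.

The ellipsoid method finds a feasible point of value at most $4\delta r+1$. Round its entries down to multiples of $1/Q$. This preserves feasibility and moves the point by at most $1$ in $\one\cdot$. The resulting cut norm is at most $4\delta r+2\le26\delta\rt$, by~\eqref{eq:groth} and~\eqref{eq:large}.
\end{proof}

\subsection{Finding a Model in Small Space}\label{sec:small}

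In version (b), we cannot write down a dense matrix. We first show how to detect a large cut norm when the entries can only be queried.

\begin{lemma}\label{lem:witness}
Suppose that we can query the entries of an $n\times n$ matrix $Z$ of polynomially bounded integers. In deterministic polynomial time and $\Ot(n/\delta)$ bits, we can find $x,y\in\{-1,1\}^n$ with
\[
 \cut Z\le8\delta\one Z+\frac2\delta\,x^\top Zy .
\]
\end{lemma}
\begin{proof}
Let $Y=\left(\begin{smallmatrix}0&Z\\Z^\top&0\end{smallmatrix}\right)$ and $d_i=\sum_j|Y_{ij}|$. Ignore the indices with $d_i=0$. Let $\Delta$ be the diagonal matrix in which $\Delta_i$ is the least power of two that is at least $d_i$. Set
\[
 V=\sum_i\Delta_i\le4\one Z,\qquad H=Y-\delta\Delta .
\]

\emph{Finding a direction.} Given a set $U$ of indices, we either find a vector $v\ne0$ supported on $U$ with $v^\top Hv\ge0$, or conclude that
\begin{equation}\label{eq:spectral}
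 v^\top Yv\le2\delta\,v^\top\Delta v\quad\text{for all $v$ supported on $U$}.
\end{equation}
Restrict $Y$ and $\Delta$ to $U$, and let $P=(I+\Delta^{-1}Y)/2$. This matrix is self-adjoint for the inner product $\langle a,b\rangle_\Delta=a^\top\Delta b$. Its eigenvalues lie in $[0,1]$, because $|v^\top Yv|\le\sum_id_iv_i^2$. With $\mu=(1+\delta)/2$, we have $v^\top Hv=2\langle v,(P-\mu I)v\rangle_\Delta$.

We test the vectors $v_i=P^k\mathbf e_i$ for $i\in U$, one at a time, where $\mathbf e_i$ is a standard basis vector. Suppose that~\eqref{eq:spectral} fails. Then the largest eigenvalue of $P$ satisfies $\rho_1>1/2+\delta\ge(1+\delta/2)\mu$. Summing over the eigenvalues $\rho$ of $P$, we get
\[
 \sum_{i\in U}\frac{\langle v_i,(P-\mu I)v_i\rangle_\Delta}{\Delta_i}
 =\sum_\rho\rho^{2k}(\rho-\mu)
 \ge\frac\delta2\rho_1^{2k}-2n\mu^{2k}.
\]
The right side is positive for a suitable $k=O(\delta^{-1}\log n)$. Hence some $v_i$ has $v_i^\top Hv_i>0$. The entries of $v_i$ are dyadic rationals with $O(k\log n)$ bits, so we can compute them exactly in the stated space.

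\emph{The walk.} Maintain a point $z$ with coordinates in $[-1,1]$, initially zero. Let $U=\{i:|z_i|<1\}$, and let $F$ be the set of the other indices. As long as the search returns a direction $v$, consider the segment in which the line $z+\mathbb Rv$ meets the cube. The function $w\mapsto w^\top Hw$ is convex on this segment. Move $z$ to an endpoint at which the function is at least its current value. Then round each coordinate towards zero to a multiple of $1/G$, where $G=8n/\delta^2$.

Each step adds an index to $F$, so there are at most $2n$ steps. Each rounding changes $z^\top Hz$ by at most $2\one H/G\le4V/G$. At the end, therefore, $z^\top Hz\ge-\delta^2V$, which gives
\[
 \sum_{i\in F}\Delta_i\le z^\top\Delta z\le\frac{z^\top Yz}\delta+\delta V .
\]
For any sign vector $w$, the entries of $Y$ inside $U$ contribute at most $2\delta V$ to $w^\top Yw$, by~\eqref{eq:spectral}. The other entries contribute at most $2\sum_{i\in F}\Delta_i$. Consequently,
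\[
 \cut Z=\frac12\max_w w^\top Yw\le2\delta V+\frac{z^\top Yz}\delta .
\]
Write $z=(z',z'')$, so that $z^\top Yz=2z'^\top Zz''$. Let $x$ be a sign vector of $Zz''$, and let $y$ be a sign vector of $Z^\top x$. Then $x^\top Zy\ge x^\top Zz''\ge z'^\top Zz''$, and the lemma follows.
\end{proof}

The inequality in Lemma~\ref{lem:witness} is homogeneous in $Z$, so the lemma also applies when the entries are multiples of $1/Q$.

Algorithm~\ref{alg:model} uses these sign vectors to correct a candidate model repeatedly. For a real matrix $\lambda$, define
\[
 D(\lambda)_e=\frac{W_e}{1+\exp(-\lambda_e)} .
\]
Let $\overline D(\lambda)_e$ be a multiple of $1/Q$ in $[0,W_e]$ within $2/Q$ of this value, computed by a fixed deterministic rule. Then $\one{\overline D(\lambda)-D(\lambda)}\le1$.

\begin{algorithm}[ht]
\caption{Small-Space Model}\label{alg:model}
\DontPrintSemicolon
\KwIn{The signs $\sigma$, the sample $\widetilde D$ and the estimate $\rt$}
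Let $L=\lceil\ln M\rceil$ and $\kappa=\delta^2/6$. Set $\lambda_e=-L$ for all $e$.\;
\While{true}{
 \eIf{$\one{\overline D(\lambda)}>2\rt$}{
  Set $g_e=1$ for all $e$.\label{line:mass}\;
 }{
  Apply Lemma~\ref{lem:witness} to $Z=\sigma\circ(\overline D(\lambda)-\widetilde D)$ to obtain $x,y$.\;
  \lIf{$x^\top Zy\le\delta^2\rt$}{\Return{$\overline D(\lambda)$}}
  Set $g_{ij}=\sigma_{ij}x_iy_j$ for all $i,j$.\label{line:cut}\;
 }
 $\lambda\gets\lambda-\kappa g$\;
}
\end{algorithm}

\begin{lemma}\label{lem:boost}
In version (b), Algorithm~\ref{alg:model} returns a model after at most $24(L+1)/\delta^4$ updates. It runs in polynomial time and $\Ot(n/\delta^4)$ bits.
\end{lemma}
\begin{proof}
When the algorithm returns, $\one{\overline D(\lambda)}\le2\rt$, and hence $\one Z\le3\rt$. Lemma~\ref{lem:witness} gives $\cut Z\le24\delta\rt+2\delta\rt$. So the output is a model.

To bound the number of updates, let $\varphi_e(t)=W_e\ln(1+\exp t)$ and consider the potential
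\[
 \Phi(\lambda)=\sum_e\bigl(\varphi_e(\lambda_e)-D^*_e\lambda_e\bigr).
\]
It is nonnegative, since $\varphi_e(t)\ge W_e\max(t,0)\ge D^*_et$. Initially, it is at most $M\exp(-L)+rL\le r(L+1)$. We have $\varphi_e'(\lambda_e)=D(\lambda)_e$ and $0\le\varphi_e''\le\varphi_e'$. In particular, changing $\lambda_e$ by at most $\kappa$ multiplies $D(\lambda)_e$ by at most $\exp\kappa\le1.01$.

We first bound the mass of $D=D(\lambda)$. Initially, $\one D\le1$. An update from Line~\ref{line:mass} decreases the mass. An update from Line~\ref{line:cut} starts at a mass of at most $2\rt+1\le2.1r$. Thus, $\one D\le2.2r$ at all times.

Next, we claim that every update satisfies
\begin{equation}\label{eq:progress}
 \sum_eg_e(D_e-D^*_e)\ge\delta^2r/2 .
\end{equation}
For Line~\ref{line:mass}, the sum is at least $2\rt-1-r\ge0.98r-1$. For Line~\ref{line:cut}, Lemma~\ref{lem:sample} shows that the sum is at least
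\[
 x^\top Zy-1-2\eta r\ge0.99\delta^2r-1-0.2\delta^2r .
\]
In both cases,~\eqref{eq:progress} follows, because $1\le\delta^2r/500$ by~\eqref{eq:large}.

Taylor's theorem now gives
\[
 \Phi(\lambda-\kappa g)-\Phi(\lambda)
 \le-\kappa\frac{\delta^2r}2+\frac{\kappa^2}2\cdot1.01\one D
 \le-\kappa\frac{\delta^2r}2+\frac32\kappa^2r
 =-\frac{\delta^4r}{24}.
\]
This proves the bound on the number of updates.

We never store $\lambda$ explicitly. For each update, we store its type and, if applicable, the $2n$ signs $x,y$. Each $\lambda_e$ equals $-L$ plus an integer multiple of $\kappa$, and it can be recomputed from this list and $\sigma_e$. The list and the sample take $\Ot(n/\delta^4)$ bits. They give access to the entries of $\overline D(\lambda)$ and $Z$, which is all that Lemma~\ref{lem:witness} and the test on the mass require.
\end{proof}

\subsection{Rounding the Model}\label{sec:rounding}

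We use a tail bound of Bellare and Rompel~\cite{BR}. Let $k\ge4$ be even, and let $\Xi$ be a sum of $k$-wise independent random variables in $[0,1]$, with $\mathbb E[\Xi]=\mu$. Then, for every $a>0$,
\begin{equation}\label{eq:br}
 \Pr[|\Xi-\mu|\ge a]\le8\Bigl(\frac{k\mu+k^2}{a^2}\Bigr)^{k/2}.
\end{equation}

\begin{lemma}\label{lem:rounding}
The matrix $B$ in Line~\ref{line:round} of Algorithm~\ref{alg:main} is an instance. With probability at least $1-16\cdot4^{-n}$, we have $\cut{\sigma\circ(\widehat D-\overline D)}\le\delta r$.
\end{lemma}
\begin{proof}
The entry $\widehat D_e$ is $\overline D_e$ rounded up or down, and its expectation is $\overline D_e$. Since $W_e$ is an integer, $\widehat D_e\in[0,W_e]$. The entry $B_e$ equals $\widehat D_e$ or $W_e-\widehat D_e$, so $B$ is an instance.

The variables $\xi_e=\widehat D_e-\lfloor\overline D_e\rfloor\in\{0,1\}$ are $4n$-wise independent, and their expectations sum to at most $2\rt\le3r$. Fix $x,y\in\{-1,1\}^n$, and divide the entries into two classes according to the sign $\sigma_{ij}x_iy_j$. Apply~\eqref{eq:br} to each class, with $k=4n$ and $a=\delta r/2$. By~\eqref{eq:large},
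\[
 \frac{k\mu+k^2}{a^2}\le\frac{48nr+64n^2}{\delta^2r^2}\le\frac{112n}{\delta^2r}\le\frac14 .
\]
Hence $x^\top(\sigma\circ(\widehat D-\overline D))y\le\delta r$, except with probability $16\cdot4^{-2n}$. Take a union bound over the $4^n$ pairs $(x,y)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
We have $B-A=\sigma\circ(\widehat D-D^*)$. Lemma~\ref{lem:rounding}, Definition~\ref{def:model} and Lemma~\ref{lem:sample} give
\[
 \cut{B-A}\le\delta r+26\delta\rt+2\eta r\le30\delta r .
\]
The model is found by Lemma~\ref{lem:convex} or Lemma~\ref{lem:boost}. For $h$, we take a random polynomial of degree less than $4n$ over the field with $Q$ elements, which needs $\Ot(n)$ bits. Each $B_e$ can be computed from $X_e$, $W_e$, $\overline D_e$ and $h(e)$.
\end{proof}

\subsection{Combining the Rounds}

The next lemma is the only place in the analysis where we use the width.

\begin{lemma}\label{lem:cost}
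For all instances $A,B$ and all $X\in\cX$, we have $|\cost_B(X)-\cost_A(X)|\le5\gamma\cut{B-A}$.
\end{lemma}
\begin{proof}
For an instance $A$, we have $|A_e-W_eX_e|=W_eX_e+A_e(1-2X_e)$. With $Z=B-A$, the difference of the costs is therefore $\sum_eZ_e-2\sum_eZ_eX_e$. The first sum is at most $\cut Z$ in absolute value. Since $Z_e=0$ whenever $W_e=0$, the definition of width and~\eqref{eq:groth} give $|\sum_eZ_eX_e|\le\gamma\sdp(Z)\le2\gamma\cut Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
W.h.p., the conclusions of Lemmas~\ref{lem:stream} and~\ref{lem:round} and the guarantee of $\cA$ hold in all rounds. Let $X^*$ be optimal for $A$. Let $X^t$ be the solution after round $t$, and let $r_t=\cost_A(X^t)$, with $r_0=\one A\le M$. In round $t$, the residual has $r=r_{t-1}$. Applying Lemma~\ref{lem:cost} to $X^t$ and to $X^*$, we get
\begin{align*}
 r_t&\le\cost_B(X^t)+150\gamma\delta\,r_{t-1}\\
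 &\le\alpha\cost_B(X^*)+150\gamma\delta\,r_{t-1}\\
 &\le\alpha\cdot\opt+150(\alpha+1)\gamma\delta\,r_{t-1}
 \le\alpha\cdot\opt+\frac\eps4r_{t-1}.
\end{align*}
Note that the initial zero matrix need not belong to $\cX$. Unrolling the recurrence gives
\[
 r_T\le\frac{\alpha\cdot\opt}{1-\eps/4}+\Bigl(\frac\eps4\Bigr)^TM
 \le\Bigl(1+\frac\eps3\Bigr)\alpha\cdot\opt+\frac\eps4 .
\]
If $\opt\ge1$, this is at most $(1+\eps)\alpha\cdot\opt$. If $\opt=0$, then $r_T=0$, since costs are integers.

The memory used during the stream is bounded by Lemma~\ref{lem:stream}. In version (b), we run $\cA$ on the implicit representation of $B$ from Lemma~\ref{lem:round}. We keep only the previous solution and the current one, which adds $O(S)$ bits. If a failure event would make the algorithm exceed its time or memory bound, we abort.
\end{proof}

\section{Applications and Lower Bounds}\label{sec:apps}

To apply Theorem~\ref{thm:main}, it suffices to bound the width. The following standard factorization covers most of our examples. Let $\ell=\lceil\log_2n\rceil+1$.

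\begin{lemma}\label{lem:interval}
Suppose that the columns of a Boolean matrix can be ordered so that the ones in each row form at most $k$ intervals. Then the matrix has width at most $\ell\sqrt{2k}$.
\end{lemma}
\begin{proof}
Use one coordinate for each dyadic interval of the column order. The ones in row $i$ form a disjoint union of at most $2k\ell$ dyadic intervals. Let $u_i$ indicate these intervals, and let $v_j$ indicate the $\ell$ dyadic intervals containing column $j$. Then $\langle u_i,v_j\rangle$ is the entry $(i,j)$, with $\|u_i\|\le\sqrt{2k\ell}$ and $\|v_j\|\le\sqrt\ell$. Rescale the two families of vectors to make the bounds equal.
\end{proof}

\subsection{Ranking}

\begin{corollary}\label{cor:ranking}
For every fixed $\eps>0$, feedback arc set in tournaments has a single-pass $(1+\eps)$-approximation in dynamic streams that runs in polynomial time and uses $\Ot(n)$ bits in total. Kemeny rank aggregation with polynomially many voters has such an algorithm with $\Ot(n)$ bits during the stream and polynomial space afterwards. Both guarantees hold w.h.p.
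\end{corollary}
\begin{proof}
Let $m$ be the number of voters, with $m=1$ for a tournament. For $i<j$, let $W_{ij}=m$, and let $A_{ij}$ count the votes that put $i$ before $j$. All other entries are zero. Represent an order $\pi$ by the matrix with $X_{ij}=1$ exactly when $\pi(i)<\pi(j)$. Then $\cost_A(X)$ counts the comparisons that $\pi$ contradicts. After sorting the columns by $\pi$, each row of $X$ has at most one interval of ones. So the width is $O(\log n)$.

After division by $m$, every instance gives the two directions of each pair weights that sum to one. The scheme of~\cite{KS} therefore applies, and Theorem~\ref{thm:main}(a) gives the claim for rank aggregation.

For tournaments, the algorithm of~\cite{BJW} is a $(1+\eps)$-approximation that takes $\poly(n)2^{\poly(1/\eps)}$ time, $p$ passes and $n^{1+1/p}\poly(\eps^{-1}\log n)$ space. With $p=\lceil\log_2n\rceil$, it is an offline algorithm that runs in $\Ot(n)$ bits. Apply Theorem~\ref{thm:main}(b). In both cases, rescale $\eps$ by a constant.
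\end{proof}

\subsection{Clustering and Low-Rank Approximation}

\begin{corollary}\label{cor:clustering}
For every fixed $\eps>0$, one pass over a dynamic stream with $\Ot(n)$ bits, followed by polynomial-time post-processing, achieves the following ratios w.h.p.
\begin{enumerate}
\item[(i)] $1.3865+\eps$ for correlation clustering, and for consensus clustering of polynomially many partitions.
\item[(ii)] $3+\eps$ for correlation clustering on complete multipartite graphs with known parts.
\item[(iii)] $1+\eps$ for approximating a binary matrix in Hamming distance by one of fixed rank $k$, over $\mathbb F_2$ or the Boolean semiring.
\end{enumerate}
\end{corollary}
\begin{proof}
For a partition, let $u_i=v_i$ be the basis vector indexed by the cluster of $i$. This gives width $1$. For (i), use the algorithm of~\cite{GS}, which also applies when the positive and negative weights of each pair sum to one. For (ii), set $W$ to zero inside the parts and use~\cite{CMSY}.

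A matrix of rank at most $k$ in (iii) has at most $2^k$ distinct rows. Let $u_i$ indicate which of them is row $i$, and let $v_j$ list their entries in column $j$. After rescaling, this gives width $2^{k/2}$. Use the schemes of~\cite{Ban,Fomin}. In each case, Theorem~\ref{thm:main}(a) applies.
\end{proof}

\subsection{Editing to a Hereditary Property}

A graph property $\Pi$ is \emph{hereditary} if it is closed under isomorphisms and induced subgraphs. We assume that it contains graphs of every order. In \emph{$\Pi$-editing}, we must output a graph in $\Pi$ that differs from the input in as few pairs as possible.

Our lower bounds use the following observation.

\begin{lemma}\label{lem:count}
Suppose that a fitting problem has $N$ instances with $\opt=0$. A single-pass algorithm that achieves a finite ratio with probability at least $1/2$ must hold at least $\log_2N-1$ bits at the end of the stream.
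\end{lemma}
\begin{proof}
On each of these instances, a correct output $X$ satisfies $W\circ X=A$ and so determines the input. Fix the random choices so that the algorithm is correct on at least $N/2$ of them. These inputs must lead to distinct memory states.
\end{proof}

\begin{theorem}\label{thm:dichotomy}
Every hereditary property $\Pi$ satisfies one of the following.
\begin{enumerate}
\item[(i)] Every single-pass algorithm with a finite ratio for $\Pi$-editing needs $\Omega(n^2)$ bits, even with unlimited time and no deletions.
\item[(ii)] There is a constant $d$ such that every polynomial-time $\alpha$-approximation for $\Pi$-editing yields a polynomial-time single-pass $(1+\eps)\alpha$-approximation in dynamic streams, using $\Ot(n^{2-1/d}\alpha^2/\eps^2)$ bits during the stream.
\end{enumerate}
\end{theorem}
\begin{proof}
Call a vertex set \emph{shattered} if each of its subsets is its intersection with the neighborhood of some vertex.

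First suppose that graphs in $\Pi$ have arbitrarily large shattered sets. Let $a=\lfloor n/2\rfloor$. Take a shattered set of size $a+\lceil\log_2n\rceil$ and a subset $U$ of it of size $a$. Each subset of $U$ is then the neighborhood in $U$ of at least $n$ vertices. We can thus choose $n-a$ distinct vertices outside $U$ with any prescribed neighborhoods in $U$. By heredity, $\Pi$ contains at least $2^{a(n-a)}$ graphs on $[n]$. Lemma~\ref{lem:count} gives (i).

Otherwise, there is a constant $d\ge2$ that bounds the size of all shattered sets. By the Sauer--Shelah lemma, neighborhoods have $O(m^d)$ distinct intersections with any set of $m$ vertices. Adjacency is symmetric, so any $m$ neighborhoods divide the vertices into $O(m^d)$ classes according to membership. Chazelle and Welzl~\cite{CW} showed that the $n$ points of a set system with this property can be ordered so that each set separates only $O(n^{1-1/d}\log n)$ consecutive pairs. Lemma~\ref{lem:interval} then gives width $\gamma$ with $\gamma^2=\Ot(n^{1-1/d})$, and Theorem~\ref{thm:main}(a) gives (ii).
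\end{proof}

For many familiar classes, the width is polylogarithmic. Suppose that each vertex has a list of real labels, and that adjacency of $i$ and $j$ is a Boolean function of $q=O(1)$ comparisons between a label of $i$ and a label of $j$. This holds for threshold, interval, permutation and circle graphs. Each comparison, and its negation, has width at most $\sqrt2\,\ell$ by Lemma~\ref{lem:interval}. Bounds on the width multiply under entrywise products, by tensoring the vectors, and add under sums, by concatenating them. Expanding the Boolean function over its satisfying assignments gives width $O(\log^qn)$. Theorem~\ref{thm:main}(a) thus transfers every polylogarithmic offline ratio for these classes to one pass with $\Ot(n)$ bits, for fixed $\eps$.

\begin{remark}\label{rem:lower}
For $1\le\gamma\le\sqrt n$, let $W$ be the all-ones matrix, and let $\cX$ consist of all Boolean matrices supported on the first $\lfloor\gamma^2\rfloor$ columns. Taking the rows as the $u_i$ and basis vectors as the $v_j$, and rescaling, gives width $\gamma$. The problem is trivial offline, but Lemma~\ref{lem:count} requires $\Omega(n\gamma^2)$ bits. So the bound in Theorem~\ref{thm:main}(a) is tight in $n$ and $\gamma$, up to logarithmic factors. It need not be tight for each individual problem. In particular, we leave open whether $\Ot(n)$ bits suffice for every hereditary property with $2^{\Ot(n)}$ graphs on $n$ vertices.
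\end{remark}

\end{document}
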